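\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\renewcommand{\AA}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\sgn}{\operatorname{sgn}}
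\newcommand{\out}{\mathrm{out}}
\newcommand{\GS}{\mathrm{GS}}

\begin{document}

\title[The Perutz--Siebert Conjecture]{The Perutz--Siebert Conjecture\\ via Holomorphic Corals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi$ be the symplectic monodromy of a projective semistable degeneration of Calabi--Yau manifolds of any dimension. We construct a canonical basis of $\bigoplus_{k\ge0}HF^0(\phi^k)$ and show that the structure constants of the pair-of-pants product in this basis are punctured log Gromov--Witten invariants. Hence, over the Novikov field, this ring is the homogeneous coordinate ring of the Gross--Siebert mirror, as conjectured by Perutz and Siebert.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and context}
A maximal degeneration $X\to S$ of Calabi--Yau manifolds determines two graded rings, and each should be the homogeneous coordinate ring of the mirror. The first is the \emph{ring of theta functions} $R_\GS$ of Gross and Siebert \cite{GS}. It has a basis $\vartheta_p$ indexed by the set $B(\ZZ)$ of integral points of the cone over the Kontsevich--Soibelman skeleton. Its structure constants are punctured log Gromov--Witten invariants $N^A_{pqr}$. The second is
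\[
R_\phi=\bigoplus_{k\ge0}HF^0(\phi^k),
\]
the degree-zero fixed point Floer cohomology of the powers of the monodromy $\phi$, with the pair-of-pants product. The first ring is accessible to algebraic and tropical computation, and the second is directly related to the Fukaya category.

Perutz and Siebert conjectured that the two rings are isomorphic; see the introductions of \cite{BH,Kr}. The model case is the Tate curve. There Arg\"uz \cite{Ar} matched the two product rules using tropical corals and log corals, and expected the correspondence to extend to higher dimensions. We prove the conjecture in all dimensions, with coefficients in the Novikov field $\Lambda$.

\begin{theorem}\label{main}
Let $X\to S$ be a projective semistable degeneration of Calabi--Yau manifolds, and let $\omega$ be a K\"ahler form on $X$. There is a canonical homogeneous basis $\{\theta_p\}_{p\in B(\ZZ)}$ of $R_\phi$ such that
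\begin{equation}\label{product}
\theta_p\cdot\theta_q=\sum_{r\in B(\ZZ)}\sum_A N^A_{pqr}\,T^{\omega(A)}\,\theta_r .
\end{equation}
Thus $\vartheta_p\mapsto\theta_p$ is an isomorphism of graded $\Lambda$-algebras $R_\GS\cong R_\phi$.
\end{theorem}

Here Calabi--Yau means only that the canonical bundle is trivial. The degeneration need not be maximal, minimal or toric, and components of the central fiber outside the skeleton may even be non-reduced (\S\ref{setup}). One consequence is that the polarized Gross--Siebert mirror over $\Lambda$ is a symplectic invariant: it depends only on a smooth fiber with its graded monodromy. Remark~\ref{lattice} gives a version over $\QQ[[T]]$.

\subsection{Outline of the paper}

\subsubsection{Theta classes}
Pull the degeneration back by $t=z^k$ and attach a cylindrical end to the $z$-disc. The class $\theta_p$ counts holomorphic sections that meet the central fiber with contact order $p$. Such sections could bubble into the central fiber, which contains many rational curves. In \S\ref{sec:ring} we use the residue theorem to show that these bubbles occur only over a proper subvariety of the space of leading coefficients of a section. This lets us define $\theta_p$ by classical transversality in \S\ref{sec:theta}. A K\"ahler form of Poincar\'e type then gives the following.

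\begin{theorem}[see Theorem~\ref{basis} for details]
The classes $\theta_p$ of degree $k$ form a basis of $HF^0(\phi^k)$, and $HF^j(\phi^k)=0$ for $j<0$.
\end{theorem}

\subsubsection{Holomorphic corals and log maps}
The product $\theta_p\cdot\theta_q$ counts sections over $t=z^{k_1}(z-\varepsilon)^{k_2}$. Near $z=0$ these are discs with trees of spheres attached, which we call \emph{holomorphic corals}. As $\varepsilon\to0$ they converge to a punctured log map attached to a disc. The disc plays the role of a non-complete component of a log coral in \cite{Ar}.

It cannot be completed to a rational curve in $X$. In \S\ref{sec:corals} we therefore embed $X$ in a degeneration $P$ on which a commutative group acts with an open orbit. Birkhoff factorization in this group turns each coral into a complete stable log map. These maps form an unobstructed algebraic family over the $\varepsilon$-line. Near the curves that matter, its scheme-theoretic fiber over $\varepsilon=0$ is the Gross--Siebert moduli space for $P$.

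\subsubsection{Comparison of the counts}
Rational curves may sweep out divisors in the smooth fibers, so the counts are virtual even for $\varepsilon\ne0$. In \S\ref{sec:proof} we cut out the curves lying in $X$ by a section of a vector bundle on this family. Its Euler number is $N^A_{pqr}$ at $\varepsilon=0$ and gives the Floer count at $\varepsilon\neq0$.

\subsection{Related work and future aspects}
The closest result is due to Bai and Haney \cite{BH}. For maximal degenerations of strict Calabi--Yau manifolds they identify $R_\phi$ at lowest energy with the Stanley--Reisner ring of the skeleton. This corresponds to the ranks in Theorem~\ref{basis} and to the terms $A=0$ of \eqref{product}. Assuming commutativity and the existence of a tropical Lagrangian section, they also embed perfect complexes on $\operatorname{Proj}R_\phi$ in the Fukaya category. Theorem~\ref{main} identifies that variety, over $\Lambda$, with the Gross--Siebert mirror. Commutativity of $R_\phi$ was proved by Krutowski \cite{Kr}, and the ring was computed for Dehn twists of surfaces in \cite{JYZ}.

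Several of our tools have precedents.
\begin{itemize}
\item The classes $\theta_p$ are versions of Seidel's section counts \cite{Se} and of the log PSS classes of Ganatra and Pomerleano \cite{GP,Po}, which are also used in \cite{BH}.
\item The use of separated models to find fixed points follows McLean \cite{Mc} and Fern\'andez de Bobadilla--Pe{\l}ka \cite{FP}.
\item For affine log Calabi--Yau varieties, Keel and Yu \cite{KY} define structure constants by counting discs. Budur \cite{Bu} defines a product by colliding formal loops and compares it with that of \cite{GS}.
\item The normal cone argument in \S\ref{sec:proof} is modeled on Siebert \cite{Si}. The use of curves in projective space as a global chart is in the spirit of \cite{AMS}.
\end{itemize}

We do not treat the product in positive Floer degrees. To deduce homological mirror symmetry along the lines of \cite{BH}, one still needs a Lagrangian section and a generation statement.

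\medskip
\noindent\textbf{Conventions.}
The field $\Lambda$ consists of the series $\sum a_jT^{\lambda_j}$ with $a_j\in\QQ$ and real exponents $\lambda_j\to\infty$. We write $\equiv_K$ for equality up to terms with exponent greater than $K$. Log tangent bundles are denoted by $\Theta$, and $d^cf=-df\circ J$. Cohomology of orbispaces is \v Cech cohomology with rational coefficients. We use the standard transversality, compactness, gluing and orientation results of Floer theory for closed fibers with $c_1=0$ \cite{FH,HS,MS,Se}.

\section{The Degeneration and Its Ring of Theta Functions}\label{sec:ring}

\subsection{Contact orders and leading coefficients}\label{setup}
Let $X$ be a smooth complex variety of dimension $n+1\ge2$ with a K\"ahler form $\omega$. Let $X\to S$ be a projective morphism with connected fibers onto a smooth affine curve, smooth away from $0\in S$. Let $t$ be a function on $S$ whose only zero is a simple zero at $0$. After rescaling, $t$ identifies a neighborhood of $0$ with a neighborhood of the closed unit disc $\Delta$. We assume:
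\begin{enumerate}
\item[(i)] $\operatorname{div}(t)=\sum_{i\in I}\mu_iD_i$ on $X$, where $D=\sum D_i$ has simple normal crossings;
\item[(ii)] there is $\Omega\in H^0(X,K_X+D)$ with divisor $\sum a_iD_i$;
\item[(iii)] some $a_i$ is zero, and $\mu_i=1$ whenever $a_i=0$.
\end{enumerate}
A semistable Calabi--Yau degeneration satisfies these conditions after shrinking $S$: take for $\Omega$ a generator of the direct image of $K_X+D$. We prove Theorem~\ref{main} under (i)--(iii).

A \emph{contact order} $p$ is a vector $(p_i)\in\NN^I$, with support $I(p)$, together with a connected component $Z_p$ of $\bigcap_{i\in I(p)}D_i$. Let $Z_p^\circ\subset Z_p$ be the complement of the other $D_j$. Put
\[
\deg p=\sum\mu_ip_i,\qquad a(p)=\sum a_ip_i,\qquad B(\ZZ)=\{p\mid a(p)=0\},
\]
and let $B_k\subset B(\ZZ)$ be the finite subset of degree $k$.

Suppose $k=\deg p>0$. Near $Z_p^\circ$ choose local equations $x_i$ for the $D_i$, $i\in I(p)$. Substitute $x_i=z^{p_i}w_i$ with $w_i\in\CC^*$, and divide the equation $t=z^k$ by $z^k$. These charts extend the pullback of $X\setminus D$ under $t=z^k$ to a holomorphic submersion $W_p$ over the $z$-disc. Its sections are exactly the arcs $u$ with $t\circ u=z^k$ and contact order $p$. Its vertical tangent bundle is the pullback of $\Theta_{X/S}$.

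The central fiber $T_p$ of $W_p$ is the hypersurface $t=1$ in the torus bundle $\prod_{i\in I(p)}\cO(D_i)^\times$ over $Z_p^\circ$. It has dimension $n$, and by (iii) it is connected if $p\in B(\ZZ)$. The value $c(u)\in T_p$ of a section at $z=0$ is its \emph{leading coefficient}. We write $c_i$ for the coordinates $w_i$ of a point $c\in T_p$.

\subsection{Punctured log maps}\label{punctured}
Let $\mathbf p$ be either one contact order $(p)$ or a pair $(p,q)$. Fix a contact order $r\ne0$, a class $A\in H_2(X,\ZZ)$ and a point $c\in T_r$. We consider genus zero stable punctured maps $f$ \cite{ACGS} of class $A$ over fine saturated log schemes $W$. They have one or two marked points $\mathsf x_1,\mathsf x_2$ with contact orders $\mathbf p$, and a punctured point $\mathsf x_\out$ with contact order $-r$.

To impose the \emph{point constraint} $c$, we require that $\mathsf x_\out$ map to the point of $Z_r^\circ$ under $c$. For a local coordinate $w$ at $\mathsf x_\out$ we also give a section $\delta$ of $\cM_W$ that maps to zero in $\cO_W$, transforms like $dw|_{\mathsf x_\out}$, and satisfies
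\begin{equation}\label{constraint}
f^\flat(x_i)=(\delta/w)^{r_i}e_i,\qquad e_i\text{ a unit},\quad e_i(\mathsf x_\out)=c_i\qquad(i\in I(r)).
\end{equation}
Denote the moduli stack by $M(X;\mathbf p,r,A,c)$. This is the point-constrained moduli space of \cite[\S3]{GS}, with its defining fiber product written out. The section $\delta$ is the morphism to $B\mathbb G_m^\dagger$, and $c$ specifies the morphism from $B\mathbb G_m^\dagger$ to the evaluation stack. We use the following facts from \cite[\S\S1, 3]{GS}.
\begin{itemize}
\item It is a proper Deligne--Mumford stack, and letting $c$ vary gives a stack of finite type over $T_r$. It is empty unless $D_i\cdot A=p_i+q_i-r_i$ for all $i$, where $q=0$ if $\mathbf p=(p)$. In particular $\deg r=\deg p+\deg q$.
\item For $\mathbf p=(p,q)$, the complex $R\pi_*f^*\Theta_X(-\mathsf x_\out)$ defines a perfect obstruction theory relative to the pure-dimensional stack $\mathfrak M$ of constrained maps to the Artin fan. For $p,q,r\in B(\ZZ)$ the virtual class has dimension zero. Its degree $N^A_{pqr}$ is independent of $c$.
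\end{itemize}
The ring $R_\GS$ is $\bigoplus_{p\in B(\ZZ)}\Lambda\vartheta_p$, with unit $\vartheta_0$ and structure constants $\sum_AN^A_{pqr}T^{\omega(A)}$. These series converge, since curves in $D$ of bounded area lie in finitely many classes.

The point constraint is exactly the datum needed to attach a disc. The next lemma holds for any normal crossings target.

\begin{lemma}\label{cut}
Let $u$ be an arc with contact order $r\neq0$ and leading coefficient $c$. Consider log maps over $W$ whose domain is a constant disc, mapped by $u$, with a complete genus zero curve $C'$ attached by a node at $z=0$. Restriction to $C'$ is an equivalence between these and prestable punctured maps with contact order $-r$ and point constraint $c$ at the node.
\end{lemma}

\begin{proof}
At the node the log structure is generated over $\cM_W$ by $\tilde z,w$ with $\tilde zw=\delta\in\cM_W$. Since the node persists, $\delta$ maps to zero in $\cO_W$. Normalize $\tilde z$ to lift the function $z$, extended by zero on $C'$. Then $\delta$ transforms like $dw$ at the node. As $x_i\circ u$ is invertible for $z\neq0$, we have $f^\flat(x_i)=\tilde z^{r_i}e_i$ for a unit $e_i$ with value $c_i$ at the node. Substituting $\tilde z=\delta/w$ gives \eqref{constraint}.

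Conversely, $\delta$ defines the log structure at the node. The unit $e_i$ in \eqref{constraint} glues to the unit $z^{-r_i}\,x_i\circ u$ on the disc, and this defines the map. The two constructions are inverse to each other.
\end{proof}

\subsection{General point constraints}
The Calabi--Yau condition controls bubbling through the following result.

\begin{proposition}\label{general}
Let $0\ne r\in B(\ZZ)$ and $K\in\RR$. For $c$ outside a proper Zariski closed subset of $T_r$, the following hold for all contact orders $p,q$ and all $A$ with $\omega(A)\le K$.
\begin{enumerate}
\item[(i)] $M(X;(p),r,A,c)$ is empty.
\item[(ii)] For every curve in $M(X;(p,q),r,A,c)$, the point $\mathsf x_\out$ lies on the chain of components joining $\mathsf x_1$ to $\mathsf x_2$.
\end{enumerate}
\end{proposition}

We write $\cS_r(K)$ for the smallest such subset. It increases with $K$.

\begin{proof}
Only finitely many triples $(p,q,A)$ occur. If the statement fails, there is a smooth variety $W$, an \'etale map $c:W\to T_r$, and a family over $W$ of curves violating (i) or (ii). Shrink $W$ so that the topological type is constant and the log structure splits with constant ghost sheaf. A local homomorphism from that monoid to $\NN$ then gives a family
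\[
\pi:C\to W^\dagger=W\times\operatorname{Spec}\CC^\dagger,\qquad f:C\to X .
\]
Let $\kappa$ generate the log structure of the standard log point. All curves map into $D$, because $S$ is affine.

We work locally in the analytic topology on $W$. Near $f(\mathsf x_\out)$ choose $n$ sections $m_1,\dots,m_n$ of $\cM_X^{\mathrm{gp}}$ of two kinds: units restricting to coordinates on $Z_r$, and monomials in the $x_i$ whose exponents form a basis of $r^\perp\subset\ZZ^{I(r)}$. They give local coordinates on $T_r$. Since $a(r)=0$ and $\deg r>0$,
\begin{equation}\label{Omega}
\Omega=(\text{unit})\cdot\dlog t\wedge\dlog m_1\wedge\dots\wedge\dlog m_n .
\end{equation}
Call a marked point or node $\mathsf y:W\to C$ \emph{pinned} if $f(\mathsf y)=f(\mathsf x_\out)$ and each $F_j=f^\flat(m_j)$ is a unit at $\mathsf y$ with value $m_j\circ c$. By \eqref{constraint}, $\mathsf x_\out$ is pinned.

The log cotangent bundle of $C$ is an extension of $\Omega^1_{C/W^\dagger}$ by $\pi^*\Omega_W^1\oplus\cO_C\dlog\kappa$. Project $f^*\Omega$ to the part of relative degree one and take the coefficient of $\dlog\kappa$. This gives a global section
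\[
\eta\in H^0\bigl(C,\ \pi^*\Omega_W^{n-1}\otimes\omega_{C/W}(\textstyle\sum_j\mathsf x_j+\mathsf x_\out)\bigr).
\]
Along $\mathsf x_\out$ the log form $dw=w\dlog w$ vanishes, so all $n$ forms $\dlog F_j$ lie in $\pi^*\Omega^1_W$ there. By \eqref{Omega}, $\eta$ has no pole at $\mathsf x_\out$. In genus zero it follows that $\eta=0$ in case (i). In case (ii), $\eta$ vanishes on all components off the chain joining $\mathsf x_1$ to $\mathsf x_2$.

\emph{Claim: if $\eta$ vanishes on a component $C_1$ with a pinned point $\mathsf y$, then $C_1$ is contracted and all its special points are pinned.}

The map $F=(F_1,\dots,F_n)$ on the total space of $C_1$ is a submersion near $\mathsf y$, since its restriction to $\mathsf y$ is \'etale. At a general point of $C_1$ we have $f^\flat(t)=\kappa^h\cdot(\text{unit})$ with $h>0$. So near $\mathsf y$, up to a unit, $\eta$ is $h$ times the contraction of $\bigwedge_j\dlog F_j$ with a vector tangent to the fibers of $\pi$. Its vanishing says that $F$ is constant on these fibers.

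The orders in $\kappa$ of the $f^\flat(x_i)$ along $C_1$ form a nonzero vector annihilated by $r^\perp$. It is a positive multiple of $r$, so $C_1$ maps into $Z_r$. Coordinates on $Z_r$ are among the $m_j$, so $C_1$ is contracted. At any other special point of $C_1$, each $F_j$ has order zero both in $\kappa$ and in the local coordinate of $C_1$. It is therefore a unit there, with the same value as at $\mathsf y$. This proves the claim.

Apply the claim repeatedly, starting at $\mathsf x_\out$. In case (i) the whole curve is contracted. In case (ii) the whole branch off the chain that contains $\mathsf x_\out$ is contracted. Either way we obtain a contracted tree with only two special points apart from its own nodes. This contradicts stability.
\end{proof}

\section{Extending Holomorphic Corals to Log Maps}\label{sec:corals}

\subsection{An ambient degeneration}\label{ambient}
Embed $X$ in a product $\mathbf P$ of projective spaces so that each $\cO(D_i)$ is the restriction of a line bundle $\mathcal L_i$ on $\mathbf P$. Some $\mu_i$ equals $1$, so we can arrange that $\bigotimes\mathcal L_i^{\mu_i}$ is trivial. Let $P$ be the total space of $\bigoplus\mathcal L_i$, with fiber coordinates $x_i$ and the log structure of the divisors $x_i=0$.

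The canonical sections of the $\cO(D_i)$ give a strict embedding $X\subset P$, and $t$ extends to $P$ as $\prod x_i^{\mu_i}$. The bundle $\Theta_P$ is globally generated, by the vector fields of the general linear groups and of the torus $(\CC^*)^I$. So is its quotient $N=\Theta_P|_X/\Theta_X$, the normal bundle. For a globally generated bundle $F$ on a nodal curve of genus zero and a smooth point $\mathsf x$, we have
\begin{equation}\label{convex}
H^1(F(-\mathsf x))=0 .
\end{equation}

Fix a contact order $r\neq0$ and $c\in T_r$. Choose a standard affine chart $\CC^{\dim\mathbf P}$ of $\mathbf P$ centered at the point under $c$. Trivialize the $\mathcal L_i$ over it so that $c$ becomes $(0;1,\dots,1)$. The commutative group
\[
G=\CC^{\dim\mathbf P}\times(\CC^*)^I
\]
acts on $P$ by translations and scalings, preserving the log structure. We identify $G$ with its open orbit. Then $t$ is a character of $G$. Let $G_0$ be its kernel, and let $\mathfrak g$, $\mathfrak g_0$ be the Lie algebras. Over the affine chart, $\mathfrak g_0$ trivializes $\Theta_{P/\AA^1}$.

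Write $z^r$ for the cocharacter $(0;(z^{r_i}))$. On a small closed disc $\DD$, an arc with contact order $r$ and leading coefficient $c$ has the form
\begin{equation}\label{gamma}
u=\gamma\cdot z^r,\qquad \gamma:\DD\to G_0\text{ holomorphic},\quad\gamma(0)=1 .
\end{equation}

\subsection{A family of log maps}
Glue $P\times\CC$ to $P\times(\PP^1\setminus0)$ by $(x,z)\mapsto(z^{-r}x,z)$, and call the result $\widehat P\to\PP^1$. The section $z^r$ extends over $\PP^1$, with value $(1,\infty)$ in the second chart.

Let $Q$ be the stack of genus zero stable log maps $b$ to $\widehat P$ with the following properties:
\begin{itemize}
\item $b$ has degree one over $\PP^1$ and has the class of $A$ in $\mathbf P$;
\item the marked points $\mathsf x_j$ have contact orders $\mathbf p$, and $\mathsf x_1$ lies over $0$;
\item a further marked point $\mathsf x_\infty$ maps to $(1,\infty)$.
\end{itemize}
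If $\mathbf p=(p,q)$, we restrict to the open set where the position $\varepsilon\in\PP^1$ of $\mathsf x_2$ is finite, and put $k_1=\deg p$, $k_2=\deg q$. By \cite{AC,GSlog}, applied to a compactification of $\widehat P$, this is a Deligne--Mumford stack, proper over the corresponding stack of ordinary stable maps.

Let $C_0$ denote the component of degree one over $\PP^1$. Let $Q'\subset Q$ be the locus where $C_0$ is contracted in $\mathbf P$ and its only special points are $\mathsf x_\infty$ and one node. We give $Q'$ the stack structure defined by the vanishing of the smoothing parameter $\delta$ of this node.

\begin{lemma}\label{Q}
\begin{enumerate}
\item[(i)] $Q$ is log smooth, and $Q'\cong M(P;\mathbf p,r,A,c)$.
\item[(ii)] Let $\mathbf p=(p,q)$. Then $t\circ b=z^{k_1}(z-\varepsilon)^{k_2}$. Near $Q'$ the function $\varepsilon$ is flat of relative dimension $c_1(\Theta_P)\cdot A$.
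\item[(iii)] Near a point of $Q'$ at which $\mathsf x_\out$ lies on the chain joining $\mathsf x_1$ to $\mathsf x_2$, the ratio $\varepsilon/\delta$ is a unit.
\end{enumerate}
\end{lemma}

\begin{proof}
The gluing fixes the vector fields of the torus and of the general linear groups, so $\Theta_{\widehat P/\PP^1}$ is globally generated. The obstructions to log deformations lie in an extension of $H^1(b^*T_{\PP^1}(-\mathsf x_1-\mathsf x_\infty))=0$ by a quotient of $H^1(b^*\Theta_{\widehat P/\PP^1}(-\mathsf x_\infty))=0$. Hence $Q$ is log smooth.

On $Q'$, the restriction of $x_i$ to $C_0$ is a section of $\cO(r_i)$ vanishing only at the node, which lies over $0$. The condition at $\mathsf x_\infty$ forces $b|_{C_0}=z^r$, also in families. Lemma~\ref{cut} now gives (i).

By log smoothness $Q$ is reduced and maps with smooth domain are dense. For such maps $\varepsilon\neq0$, and $t\circ b$ is a monic polynomial with the stated zeros. This gives (ii); the dimension follows from Riemann--Roch.

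For (iii), let $C'$ be the union of the components other than $C_0$. The function $z$ vanishes on $C'$ over $\{\delta=0\}$, so $z/\delta$ is regular near $C'$ away from the node. Near the node $\tilde zw=\delta$, it is a unit times $1/w$ plus a regular function. So on $C'$ it has degree one on the component containing $\mathsf x_\out$, and is constant on each remaining branch. Its values at $\mathsf x_1$ and $\mathsf x_2$ are $0$ and $\varepsilon/\delta$. These differ under the stated hypothesis.
\end{proof}

\subsection{The extension of a coral}
Put $\tau=z^{\deg p}$ if $\mathbf p=(p)$. Put $\tau=z^{k_1}(z-\varepsilon)^{k_2}$, with $\varepsilon\neq0$ small, if $\mathbf p=(p,q)$.

\begin{definition}
A \emph{holomorphic coral} over $\tau$ in $X$ or $P$ is a stable map $v$ from $\DD$, with trees of spheres attached at interior points, such that $t\circ v=\tau$. We require that no tree be attached at a zero of $\tau$, and that the contact orders at these zeros be $\mathbf p$.
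\end{definition}

\begin{construction}\label{birkhoff}
Let $u$ be as in \eqref{gamma}, and let $v$ be a coral with $v|_{\partial\DD}$ close to $u|_{\partial\DD}$ in a H\"older norm. Splitting a Fourier series, write uniquely
\[
v=\exp(\xi^++\xi^-)\cdot u\quad\text{on }\partial\DD .
\]
Here $\xi^\pm$ are small $\mathfrak g$-valued functions, $\xi^+$ is holomorphic on $\DD$, and $\xi^-$ is holomorphic outside $\DD$ with $\xi^-(\infty)=0$. Define
\[
b=\begin{cases}(\gamma\exp\xi^+)^{-1}\cdot v&\text{over }\DD,\\ \exp(\xi^-)\cdot z^r&\text{outside }\DD.\end{cases}
\]
The two formulas agree on $\partial\DD$, so $b$ is a stable map to $\widehat P$. It meets the boundary divisors only at the marked points, with contact orders $\mathbf p$. It is therefore a point of $Q$, for the appropriate curve class. We call $b$ the \emph{extension} of $v$. Since $t\circ b$ is monic with the same zeros as $\tau$, the function $\xi^+$ takes values in $\mathfrak g_0$.
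\end{construction}

\begin{proposition}\label{limit}
Let $v_\nu$ be corals in $X$ with contact orders $\mathbf p$ that converge in the sense of Gromov. Suppose the disc component $u$ of the limit has contact order $r$ and leading coefficient $c$, and let $A$ be the class of the bubbles over $0$. Assume $A\neq0$ if $\mathbf p=(p)$, and $\varepsilon_\nu\to0$ if $\mathbf p=(p,q)$. Then, after shrinking $\DD$, a subsequence of the extensions $b_\nu$ converges in $Q$ to a point of
\[
M(X;\mathbf p,r,A,c)\subset M(P;\mathbf p,r,A,c)=Q' .
\]
\end{proposition}

\begin{proof}
Shrink $\DD$ so that \eqref{gamma} holds and all bubbles of the limit lie over $0$. Then $\xi^\pm_\nu\to0$. Since $\gamma(0)=1$, a subsequence of the underlying marked stable maps converges to $z^r$ with the same bubbles attached over $0$, possibly joined by contracted components. Under either assumption the tree over $0$ is nonempty and contains the $\mathsf x_j$.

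By properness, a further subsequence converges in $Q$, necessarily to a point of $Q'$. The corresponding punctured map has image in $X$. It factors through $X$ because $X\subset P$ is strict.
\end{proof}

\section{Theta Classes in Fixed Point Floer Cohomology}\label{sec:theta}

\subsection{Floer cohomology of the monodromy}
For $k\ge1$ and $0<\varrho\le1$, the space
\[
Y_k=\{(\theta,x)\in\RR/2\pi\ZZ\times X|_\Delta\mid t(x)=\varrho e^{ik\theta}\},
\]
with the form $\omega$, is the mapping torus of $\phi^k$. A \emph{Floer datum} consists of $\varrho$, a one-form $\alpha$ on $Y_k$ such that $\omega+d\alpha$ is K\"ahler on each fiber, and a generic fiberwise compatible almost complex structure. By Moser's argument, changing $\varrho$ or $\alpha$ amounts to a conjugation and a Hamiltonian perturbation of $\phi^k$.

An \emph{orbit} is a section $y$ of $Y_k$ over the circle tangent to $\ker(\omega+d\alpha)$. We require all orbits to be nondegenerate. They generate the $\Lambda$-vector space $CF^*(\phi^k)$, graded using the fiberwise volume form $\Omega/\dlog t$.

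\begin{definition}
Let $\Sigma$ be a Riemann surface with cylindrical ends, each carrying a Floer datum. A \emph{datum} on $\Sigma$ consists of:
\begin{enumerate}
\item[(i)] a smooth map $\tau:\Sigma\to\Delta$, equal to $\varrho e^{ik\theta}$ on each end, with finitely many zeros; these are the \emph{contact points}, and near each we fix a holomorphic coordinate of which $\tau$ is a power;
\item[(ii)] a fiberwise K\"ahler form $\omega_\Sigma=\omega+d\alpha$ on $X_\tau=\Sigma\times_\Delta X$, with $\alpha=0$ near the fibers over the contact points;
\item[(iii)] an almost complex structure $J$ on $X_\tau$, tamed by $\omega_\Sigma$ on fibers, for which the projection to $\Sigma$ is holomorphic, and which is the given integrable structure over a neighborhood of the contact points.
\end{enumerate}
On the ends, $\alpha$ and $J$ are the translation invariant ones defined by the Floer data.
\end{definition}

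We denote a datum by its $J$. A \emph{section} is a $J$-holomorphic section asymptotic to orbits, and its energy is $E(u)=\int u^*\omega_\Sigma$. Adding a compactly supported area form from $\Sigma$ to $\omega_\Sigma$ tames $J$ away from the ends. So energies are bounded below, uniformly under $C^0$-small changes of $J$, and Gromov compactness holds. Near a contact point we apply it to holomorphic maps into $X$.

Without contact points, counting rigid sections with weights $\sgn(u)T^{E(u)}$ defines the differential, the continuation maps and the pair-of-pants product. Outputs are at the ends $s\to+\infty$, where $s+i\theta$ is holomorphic. With this convention, a cycle of $m$ rational curves has $\dim HF^0(\phi^k)=km$. For $k=0$ we have $HF^0(\mathrm{id})=\Lambda\cdot1$, and we put $\theta_0=1$.

\subsection{The count of sections}
Now let $\Sigma$ be a plane with one output and one or two contact points. Sections with given contact orders are the sections of a smooth fibration, obtained by inserting the spaces $W_p$. The usual Fredholm theory therefore applies.

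Along a section, $\Omega/\dlog t$ vanishes to order $a(p)$ at a point of contact order $p$. So sections with output $y$ have expected dimension
\begin{equation}\label{index}
|y|-2a(p),\qquad\text{respectively}\qquad|y|-2a(p)-2a(q).
\end{equation}
Call a section \emph{low} if $|y|\le1$. For a path of data, use the condition $|y|\le0$ instead, and understand regularity in the parametrized sense.

\begin{definition}\label{regular}
A datum, or a path of data, is \emph{$K$-regular} if every low section $u$ with $E(u)\le K$, whatever its contact orders, satisfies the following.
\begin{enumerate}
\item[(R1)] $u$ is regular. By \eqref{index}, its contact orders then lie in $B(\ZZ)$.
\item[(R2)] At each contact point, if the order is $r$, the leading coefficient is not in $\cS_r(K-E(u))$.
\item[(R3)] $u$ meets no nonconstant $J$-sphere of area at most $K-E(u)$ in a smooth fiber.
\end{enumerate}
\end{definition}

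\begin{lemma}\label{nobubble}
Suppose $J$ satisfies \textup{(R1)} and \textup{(R2)}. Let $J_\nu\to J$ be integrable over a fixed neighborhood of the contact points. Let $u_\nu$ be low $J_\nu$-sections, possibly with spheres attached in smooth fibers, of total energy at most $K$. Then no Gromov limit of the $u_\nu$ has a bubble over a contact point. In particular contact orders are preserved in the limit.
\end{lemma}

\begin{proof}
Floer cylinders raise degree and have positive energy. So the principal part $u$ of the limit is low. If bubbles of class $A\ne0$ lie over a contact point, then $\omega(A)\le K-E(u)$. By (R1), the contact order $r$ of $u$ there lies in $B(\ZZ)$. Proposition~\ref{limit} gives a point of $M(X;(p),r,A,c(u))$. This contradicts (R2) and Proposition~\ref{general}(i).
\end{proof}

For $K$-regular data, then, low sections of energy at most $K$ degenerate only by breaking. By the lemma and Floer gluing, $K$-regularity and the resulting counts persist under small perturbations supported outside a fixed neighborhood of the contact points.

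\begin{lemma}\label{exist}
The following hold for data, and for paths relative to $K$-regular endpoints.
\begin{enumerate}
\item[(i)] Conditions \textup{(R1)} and \textup{(R2)} hold after a generic perturbation supported outside given small discs around the contact points.
\item[(ii)] If they hold, an arbitrarily small perturbation supported away from the contact points gives $K$-regularity. If \textup{(R3)} fails only for spheres over an open disc, the perturbation can be supported over that disc.
\end{enumerate}
\end{lemma}

\begin{proof}
Perturbing $J$ over any open subset of $\Sigma$ makes sections regular and their evaluation maps transverse to given submanifolds. The sets $\cS_r$ have real codimension at least two, and low sections move in families of dimension at most one. This proves (i).

For (ii), there is a closed neighborhood $U'$ of the contact points, inside the integrable region, such that (R3) holds for spheres over $U'$. Otherwise we could attach spheres to low sections at points approaching a contact point, contrary to Lemma~\ref{nobubble}. By the same lemma, (R3) over $U'$ persists under small perturbations outside $U'$. Likewise it persists over the complement of the given disc.

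Now perturb generically over the remaining region. As $c_1=0$, simple spheres in the fibers over that region, and over the end, sweep out a set of real codimension four in $X_\tau$. Meeting it is a codimension two condition on a section, so (R3) holds everywhere. Conditions (R1) and (R2) hold by genericity.
\end{proof}

For a $K$-regular datum and nonzero contact orders $\mathbf p$ in $B(\ZZ)$, set
\[
\theta^K_{\mathbf p}=\sum_{|y|=0}\ \sum_{E(u)\le K}\sgn(u)\,T^{E(u)}\,y ,
\]
where $u$ runs over the finitely many sections with contact orders $\mathbf p$ and output $y$.

\begin{proposition}\label{classes}
As $K\to\infty$, the cochains $\theta^K_{\mathbf p}$ converge modulo coboundaries to a class $\theta_{\mathbf p}\in HF^0(\phi^k)$, where $k$ is the total degree of $\mathbf p$. This class is independent of all choices, and $\theta_{(p,q)}=\theta_p\cdot\theta_q$.
\end{proposition}

\begin{proof}
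The one-dimensional moduli spaces give $d\theta^K_{\mathbf p}\equiv_K0$.

Any two data with the same end and the same vanishing orders are joined by a path. Indeed, identify the surfaces by a diffeomorphism matching the ends and the coordinates at the contact points. The ratio of the two maps $\tau$ then has a logarithm vanishing on the end, which we scale to zero. The remaining choices form contractible spaces.

A $K$-regular path shows that the two cochains differ by a coboundary, up to $\equiv_K$. Since $CF^*$ is finite-dimensional over the complete field $\Lambda$, the limit exists in $CF^0/\operatorname{im}d$ and is closed.

Next glue data for $p$ and $q$ to a generic datum on the pair of pants. By Lemma~\ref{exist} the energies on all three pieces can be bounded below by a constant $-C$ independent of $K$. Take the two planes $(K+2C)$-regular. In a limit of low sections as the necks lengthen, the orbits on the necks have total degree at most one. Neither has negative degree, by (R1), so both planar pieces are low. Lemma~\ref{nobubble} and Floer gluing show that the glued datum is $K$-regular for long necks, and that
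\[
\theta^K_{(p,q)}\equiv_K\theta_p^{K+2C}\cdot\theta_q^{K+2C}.
\]
Gluing on a continuation cylinder proves independence of the Floer datum in the same way.
\end{proof}

\section{The Theta Classes Form a Basis}\label{sec:basis}

\subsection{A metric of Poincar\'e type}
Fix $k\ge1$. Repeatedly blowing up intersections $D_i\cap D_j$ with $\mu_i+\mu_j$ minimal gives a model $X'\to X$ on which
\begin{equation}\label{separated}
\mu_i+\mu_j>k\quad\text{whenever }i\ne j\text{ and }D_i\cap D_j\ne\emptyset ;
\end{equation}
see \cite{BFLN}. These blow-ups are toroidal. Lifting arcs therefore identifies the contact orders of $X$ and $X'$, and preserves $\deg p$, $a(p)$ and $W_p$. In this section $D_i$ and $\mu_i$ refer to $X'$, and we work over $\Delta$. Each contact order of degree $k$ now has a single nonzero entry $p_i=k/\mu_i$, and $T_p\to Z_p^\circ$ is a finite covering.

Choose Hermitian metrics on the $\cO(D_i)$ so that the functions $\rho_i=-\log\|x_i\|$ satisfy
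\[
\ell:=-\log|t|=\textstyle\sum\mu_i\rho_i+\text{const}.
\]
There is a K\"ahler form $\omega'$ on $X'$ equal to $\omega+dd^c(\sum\kappa_i\rho_i+\text{smooth})$ away from $D$, with constants $\kappa_i$ as small as we wish. After adding large constants to the $\rho_i$, we obtain a K\"ahler form on $X'\setminus D$,
\[
\omega^\sharp=\omega'-\sum dd^c\log\rho_i=\omega''+\sum\frac{d\rho_i\wedge d^c\rho_i}{\rho_i^2},\qquad\tfrac12\omega'\le\omega''\le2\omega' .
\]
In its metric $|d\rho_i|\le\rho_i$. With $m=\max(\rho_i,\rho_j)$ we have
\begin{equation}\label{gram}
\langle d\rho_i,d\rho_j\rangle=\delta_{ij}\rho_i^2+O(m^3e^{-m}),\qquad\langle d\rho_i,d^c\rho_j\rangle=O(m^3e^{-m}).
\end{equation}
To see this, suppose $m=\rho_i$ is large, and let $v$ be the radial vector field of the local coordinate $x_i$. The quantities $|v|_{\omega''}$, $d\rho_l(v)+\delta_{il}$ and $d^c\rho_l(v)$ are all $O(e^{-m})$. So the metric dual of $v$ is $-d\rho_i/\rho_i^2+O(e^{-m})$. Pairing it with $d\rho_j$ and $d^c\rho_j$ gives \eqref{gram}.

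\subsection{The orbits}
Take $\varrho=e^{-L}$ with $L$ large, and consider the bounded function $f=-\sum1/\rho_i$.

Let $p$ have degree $k$ and support $\{i\}$. On $W_p$ near $T_p$ we have $\rho_i=-p_i\log|z|+\text{smooth}$. So over compact subsets of $T_p$, and in cylindrical coordinates on the base, $\omega^\sharp$ converges smoothly as $L\to\infty$ to the pullback of a K\"ahler form on $T_p$. Likewise $f$ converges to $f_p=-\sum_{j\ne i}1/\rho_j$.

The estimates \eqref{gram} also hold on $T_p$. They show that the exhaustion $\sum_{j\neq i}\rho_j^2$ increases along $\nabla f_p$ outside a compact set. We may therefore change $f_p$ on a compact set to a Morse function $\tilde f_p$ with finitely many critical points.

If $p\in B_k$, then $T_p$ is connected. By first lowering the function along a collar and then cancelling critical points, we arrange that $\tilde f_p$ has exactly one local minimum $x_p$, of any sufficiently negative value. Extend these modifications to $Y_k$ using local trivializations of $W_p$, and add a constant. This gives a function $\tilde f\ge0$ on $Y_k$ whose limit vanishes at each $x_p$, $p\in B_k$. Put $H=\eta\tilde f$, and use the form $\omega^\sharp+d(Hd\theta)$ on $Y_k$.

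\begin{lemma}\label{orbits}
For $\eta>0$ small, and $L$ large depending on $\eta$, the orbits are nondegenerate and correspond to the critical points of the functions $\tilde f_p$ with $\deg p=k$.
\end{lemma}

\begin{proof}
The orbits are the $2\pi$-periodic trajectories of
\[
R=-k\,J\nabla\ell/|d\ell|^2-J\nabla^{\mathrm{vert}}H .
\]
By \eqref{gram}, $|d\ell|$ is comparable to $L$. So for $L\ge1/\eta$ an orbit has length $O(\eta)$ in $X'\setminus D$, and each $\log\rho_i$ varies along it by $O(\eta)$. It bounds a small disc in $X'$ of area $O(\eta^2)$. The intersection numbers $p_i$ of this disc with the $D_i$ satisfy
\[
\textstyle\sum\mu_ip_i=k,\qquad2\pi p_i=-\oint d^c\rho_i+O(\eta^2).
\]

Where $d\tilde f=df$, we compute
\[
-d^c\rho_i(R)=\frac{\langle d\rho_i,d\ell\rangle\bigl(k-\eta\langle d\ell,df\rangle\bigr)-\eta\langle d\rho_i,d^c\ell\rangle\langle d^c\ell,df\rangle}{|d\ell|^2}+\eta\langle d\rho_i,df\rangle .
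\]
By \eqref{gram}, $\langle d\ell,df\rangle$ and $\langle d^c\ell,df\rangle$ are bounded. Moreover, for $\rho_i$ larger than a constant $\rho_*$,
\[
\langle d\rho_i,d\ell\rangle\ge\tfrac12\rho_i^2,\qquad|\langle d\rho_i,d^c\ell\rangle|\le1,\qquad\langle d\rho_i,df\rangle\ge\tfrac12 .
\]
Hence $-d^c\rho_i(R)\ge\eta/2$ there, for small $\eta$. Enlarge $\rho_*$ so that $d\tilde f=df$ wherever two of the $\rho_i$ exceed $\rho_*$.

Suppose that $\rho_i$ and $\rho_j$, $i\neq j$, both exceed $2\rho_*$ somewhere on an orbit. Then both exceed $\rho_*$ all along it. For each index $l$ there are two possibilities. Either $\rho_l>\rho_*$ along the whole orbit, and then $p_l>0$. Or the small disc misses $D_l$, and then $p_l=0$. Thus $k\ge\mu_i+\mu_j$, which contradicts \eqref{separated}.

So all $\rho_j$ but one are at most $2\rho_*$ on the orbit. Then $p$ is a contact order of degree $k$, and the orbit lies near a fixed compact subset of $T_p$. There the flow converges, as $L\to\infty$, to the Hamiltonian flow of $\eta\tilde f_p$. For small $\eta$, the $2\pi$-periodic orbits of that flow are the critical points, and they are nondegenerate.
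\end{proof}

\subsection{Sections of small energy}

\begin{theorem}\label{basis}
The classes $\theta_p$, $p\in B_k$, form a basis of $HF^0(\phi^k)$, and $HF^j(\phi^k)=0$ for $j<0$.
\end{theorem}

\begin{proof}
On $\CC$, with $z=e^{s+i\theta}$, take $\tau=e^{-L}e^{k\chi(s)+ik\theta}$. Here $\chi$ is nondecreasing, $\chi(s)=s$ for $s\le-1$, and $\chi(s)=0$ for $s\ge1$. Let $\beta(s)$ increase from $0$ to $1$ on $[1,2]$, and put
\[
\omega^\sharp_\Sigma=\omega^\sharp+d(\beta Hd\theta).
\]
Let $J$ preserve the $\omega^\sharp_\Sigma$-orthogonal complement of the fibers. On the fibers let it be the given complex structure, with a generic compatible perturbation for $s\ge1$ that tends to zero as $L\to\infty$. Then $J$ is integrable for $s\le-1$.

Cutting off the primitive of $\omega^\sharp_\Sigma-\omega$ near $z=0$ gives a datum. Put $E^\sharp(u)=\int u^*\omega^\sharp_\Sigma$. By Stokes' theorem, a section of contact order $q$ satisfies
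\begin{equation}\label{energies}
E^\sharp(u)=E(u)+2\pi\textstyle\sum\kappa_iq_i .
\end{equation}
Also, $E^\sharp(u)$ differs from the $\omega'$-area of $u$ by a constant depending only on the output. The form $\omega^\sharp$ is K\"ahler and $\beta'H\ge0$, so the curvature is nonnegative. Hence $E^\sharp(u)\ge0$. Moreover $E^\sharp(u)$ bounds the vertical energy of $u$, and bounds half the $\omega'$-area of its part over $s\le-1$.

Near a critical point $x$ of $\tilde f_p$, write $W_p$ as a product of a disc and a ball. As $L\to\infty$, the equation for sections in the ball converges to
\[
\partial_sw+J\partial_\theta w=\beta(s)\,\eta\nabla\tilde f_p(w).
\]
For small $\eta$, the constant solution $x$ has Fredholm index equal to the Morse index of $x$, and it is regular if $x$ is a minimum. By \eqref{index}, the corresponding orbit has degree $\operatorname{ind}(x)+2a(p)$. So there are no orbits of negative degree, and the orbits of degree zero are the orbits $y_p$ near $x_p$, $p\in B_k$.

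The implicit function theorem gives a regular section $u_p$ near the constant $x_p$. It has contact order $p$ and output $y_p$, and $E^\sharp(u_p)\to0$ as $L\to\infty$.

We claim that for some $\hbar>0$ and all large $L$, the section $u_p$ is the only one with output $y_p$ and $E^\sharp\le\hbar$. If not, there are other such sections with $L\to\infty$ and $E^\sharp\to0$. They have bounded gradient where they lie in a compact part of the ball, since otherwise rescaling would produce a definite amount of energy. Suppose they leave a smaller concentric ball. Restrict them to the largest region $s\ge s_0$ on which they stay in its closure, and pass to a limit, translating in $s$ if $s_0\to\infty$. The limit has zero energy and touches the boundary of the smaller ball. But the only orbit in the ball is $x_p$, so the limit is the constant $x_p$, a contradiction. The sections therefore stay in the ball and converge to the constant. By the implicit function theorem they equal $u_p$, proving the claim.

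Take $\hbar$ smaller than the $\omega'$-area of every rational curve, and fix $L$ with all $E^\sharp(u_p)<\hbar$. By Gromov compactness in $X'$, the claim persists under the two small perturbations of Lemma~\ref{exist}. No breaking can occur here, because $CF^{<0}=0$.

As $CF^{-1}=0$, each $\theta_q$ is a well-defined cocycle $\sum_pm_{pq}y_p$. Multiply column $q$ of $(m_{pq})$ by $T^{2\pi\sum\kappa_iq_i}$. By \eqref{energies} and the claim, the diagonal entries then have valuation less than $\hbar$, and all others have valuation at least $\hbar$. So the matrix is invertible. The cocycles $\theta_q$ form a basis of $CF^0$, and hence of $HF^0$.
\end{proof}

\begin{remark}\label{lattice}
Suppose $[\omega]$ is integral, and normalize the fixed points by their small discs, $\tilde y_p=T^{E(u_p)}y_p$. For a section $u$ with output $y_p$, the difference $E(u)-E(u_p)$ is an integer. If the $\kappa_i$ are small, \eqref{energies} shows that it is nonnegative. So the matrix expressing the $\theta_q$ in the $\tilde y_p$ has entries in $\QQ[[T]]$, and its determinant has valuation zero. The two bases span the same $\QQ[[T]]$-module. By Theorem~\ref{main}, the normalized fixed points therefore span a subring of $R_\phi$ isomorphic to the Gross--Siebert ring over $\QQ[[T]]$.
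\end{remark}

\section{Proof of the Main Theorem}\label{sec:proof}

\subsection{Set-up}\label{collision}
By Theorem~\ref{basis}, it remains to prove \eqref{product} for $p,q\in B(\ZZ)$ of positive degrees $k_1,k_2$. Put $k=k_1+k_2$ and fix $K$.

Take a $K$-regular datum $J$ on $\CC$ with one contact point. Let $U$ be a disc around it over which $\tau=z^k$, $\alpha=0$ and $J$ is integrable. Let $\chi$ be a cutoff function supported in $U$ and equal to $1$ near $0$. Over $U$, replace $\tau$ by
\[
\tau_\varepsilon=z^{k_1}(z-\chi\varepsilon)^{k_2}.
\]
Let $J_\varepsilon$ be the structure there that is the given one on fibers and preserves their $\omega$-orthogonal complement. It is integrable where $\chi\equiv1$, and $J_0=J$.

From now on nonzero values of $\varepsilon$ are taken from a fixed sequence tending to $0$. By Lemma~\ref{exist}(i), after one generic perturbation outside $U$, all these $J_\varepsilon$ satisfy (R1) and (R2).

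Let $\cZ_\varepsilon$ be the space of $J_\varepsilon$-sections with stable trees of spheres attached in smooth fibers, with contact orders $(p,q)$, output of degree zero, and total energy at most $K$. It is compact by Lemma~\ref{nobubble}.

Consider a Gromov limit of such curves as $\varepsilon\to0$. By $K$-regularity of $J$ it is unbroken, and its principal part is a rigid section $u$ with contact order $r\in B_k$. All its bubbles lie over $0$, and their class $A$ satisfies $E(u)+\omega(A)\le K$. There are finitely many such pairs $(u,A)$. For small $\varepsilon$ we get a decomposition into open and closed subsets
\[
\cZ_\varepsilon=\coprod_{(u,A)}\cZ_\varepsilon(u,A).
\]

Fix a disc $\DD$ around $0$, small enough for the constructions below to apply to each $u$. The same limit argument shows that, for small $\varepsilon$, (R3) can fail for $J_\varepsilon$ only over the interior of $\frac12\DD$. By Lemma~\ref{exist}(ii), an arbitrarily small perturbation supported there gives a $K$-regular datum $J'$.

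\begin{proposition}\label{local}
For $\varepsilon$ small and $J'$ sufficiently close to $J_\varepsilon$, the signed number of $J'$-sections near $\cZ_\varepsilon(u,A)$ is $\sgn(u)\,N^A_{pqr}$.
\end{proposition}

Summing over $(u,A)$ gives
\[
\theta^K_{(p,q)}\equiv_K\sum_{r,A}N^A_{pqr}T^{\omega(A)}\theta_r^K .
\]
Letting $K\to\infty$ and using Proposition~\ref{classes} yields \eqref{product}. So Theorem~\ref{main} follows from Proposition~\ref{local}, which we prove in the rest of this section. Fix $(u,A)$, and put
\[
c=c(u),\qquad\cZ_0=M(X;(p,q),r,A,c).
\]
If $\cZ_0$ is empty, then so is $\cZ_\varepsilon(u,A)$ for small $\varepsilon$, by Proposition~\ref{limit}. Assume it is not. Then $c_1(\Theta_X)\cdot A=-\sum a_i(p_i+q_i-r_i)=0$, so
\[
d:=c_1(\Theta_P)\cdot A=c_1(N)\cdot A .
\]

\subsection{Thickened sections}
Near $u(0)$, identify $P$ with an open subset of $X\times\CC^{l}$, where $l=\operatorname{rk}N$, so that $t$ is pulled back from $X$. This is possible because $t=\prod_{i\in I(r)}x_i$ in suitable coordinates and $X$ is transverse to the strata. We take $\DD$ so small that $u(\DD)$ lies in this chart and \eqref{gamma} holds.

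Use the chart to glue the pullback of $P$ over $\DD$ to $X_{\tau_\varepsilon}\times\CC^l$ outside $\DD$. A \emph{thickened section} is a stable section of the resulting fibration that lies near $X$, is close to $u$ outside $\frac12\DD$, and has $\CC^l$-component vanishing at infinity. We also allow spheres over the contact points, and allow $\varepsilon=0$. For example, attaching a curve in $\cZ_0$ to $u$ gives a thickened section.

Each thickened section $v$ has a linearized operator $D_v$. It acts on sections of the vertical log tangent bundle that match at the nodes.

On a neighborhood of $X$ in $P$, extend $N$ to a smooth complex vector bundle $V$ with a connection. Choose a smooth section $\mathsf s$ of $V$ that vanishes exactly on $X$, with normal derivative the identity. Near $u(\DD)$ we take $V=\CC^l$ with the trivial connection, and $\mathsf s$ the projection. We use the same choices outside $\DD$.

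The form $(\nabla\mathsf s)^{0,1}$ vanishes along $X$. By Hadamard's lemma it equals $-\mathsf B\mathsf s$ for a smooth $(0,1)$-form $\mathsf B$ with values in $\operatorname{End}_\RR V$. We take $\mathsf B=0$ near $u(\DD)$ and outside $\DD$. Define the real Cauchy--Riemann operator
\[
D^V_v=\nabla^{0,1}+\mathsf B(dv)
\]
on sections of $v^*V$ that match at the nodes and vanish at infinity. Put
\[
\cV_v=\ker D_v^V,\qquad\sigma(v)=\mathsf s\circ v\in\cV_v .
\]
Then $\sigma(v)=0$ exactly when $v$ lies in $X$. In that case, differentiating the identity $(\nabla\mathsf s)^{0,1}+\mathsf B\mathsf s=0$ shows that $D^V_v$ is the operator induced by $D_v$ on $v^*N$.

Small perturbations of $J_\varepsilon$ over $\frac12\DD$, away from the contact points, extend to the thickening so as to preserve $X$ and the complex structure of $N$. We adjust $\mathsf B$ continuously, and the definitions above apply to them too.

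\begin{lemma}\label{kernels}
If $D_v$ is surjective, it remains so for all nearby thickened sections and structures, and its kernels form a continuous orbifold vector bundle. The same holds for $D^V_v$. Both operators are surjective when $v$ is $u$ with a curve of $\cZ_0$ attached, and then
\[
\cV_v=H^0\bigl(f^*N(-\mathsf x_\out)\bigr)\cong\CC^d .
\]
\end{lemma}

\begin{proof}
Let $v_\nu\to v$, and let $\zeta_\nu$ be kernel elements of supremum norm one. These are pseudoholomorphic maps to the total space of the bundle, for the fiberwise linear almost complex structure defined by the operator. Near the zero section, that structure is tamed by the pullback of a taming form plus an exact form. After multiplication by a fixed small constant, the $\zeta_\nu$ therefore have bounded area over $\DD$.

The fibers of a vector bundle contain no spheres, so Gromov compactness produces no new nonconstant components. Outside $\DD$ we have uniform elliptic and decay estimates. Hence a subsequence converges uniformly to a kernel element on $v$ of norm one.

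Let $j$ be the index. Choose $j$ real linear functionals, given by evaluation at smooth points, that identify the kernel on $v$ with $\RR^j$. By the compactness just proved, they are injective on nearby kernels. These kernels have dimension at least $j$, so they have dimension exactly $j$ and the operators are surjective. The same compactness shows that the resulting local frames are continuous.

For the last statement, the operators on the principal component are $D_u\oplus\bar\partial$ and $\bar\partial$, where $D_u$ is the linearization in $X$. Both are invertible. The bundles $\Theta_{P/\AA^1}$ and $N$ are globally generated, so \eqref{convex} applies on the tree.
\end{proof}

We orient $\cV$ by deforming $D^V_v$ to its complex-linear part.

\subsection{Reduction to the algebraic family}
Regard $\cZ_0$ as a compact subset of $Q'\subset Q$. By (R2), Proposition~\ref{general}(ii) and Lemma~\ref{Q}, it has a neighborhood $\cN\subset Q$ on which $\varepsilon$ is flat of relative dimension $d$. The scheme-theoretic central fiber of $\cN$ is
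\begin{equation}\label{central}
\cN_0=\cN\cap M(P;(p,q),r,A,c).
\end{equation}

\begin{lemma}\label{model}
After shrinking $\cN$, there is a continuous family of thickened sections $v(b)$, $b\in\cN$, with the following properties.
\begin{enumerate}
\item[(i)] For $b\in\cN_0$, $v(b)$ is $u$ with the punctured curve attached. The zero set of $\sigma$ on $\cN_0$ is $\cZ_0$.
\item[(ii)] For small $\varepsilon\ne0$, the zero set of $\sigma$ on $\cN_\varepsilon$ is identified with $\cZ_\varepsilon(u,A)$. Near this set, $b\mapsto v(b)$ is an isomorphism of orbispaces onto the space of thickened sections with contact orders $(p,q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Outside $\frac12\DD$, each $b\in\cN$ has the form $\exp(\xi^-)\cdot z^r$ with $\xi^-$ small. We seek a small holomorphic map $\xi^+:\DD\to\mathfrak g_0$ such that $\gamma\exp(\xi^+)\cdot b$ continues, across $\partial\DD$, to a thickened section.

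This equation involves $b$ only through $(\xi^-,\varepsilon)$. Its unknowns are $\xi^+$ and the part of the section outside $\DD$. At $(\xi^-,\varepsilon)=(0,0)$ it has the solution $u$. The linearization there is $D_u\oplus\bar\partial$, regarded as a map from sections holomorphic on $\DD$ to forms on the exterior. This map is invertible. The implicit function theorem gives a unique small solution, depending smoothly on $(\xi^-,\varepsilon)$, and this defines $v(b)$.

On $\cN_0$ we have $\xi^-=0$, and hence $\xi^+=0$. The class in $X$ and the components $Z_p,Z_q$ are locally constant on the locus of curves lying in $X$. This gives (i).

Construction~\ref{birkhoff} inverts $b\mapsto v(b)$ on curves with no spheres over the contact points. By Proposition~\ref{limit}, the extensions of curves in $\cZ_\varepsilon(u,A)$ approach $\cZ_0$ as $\varepsilon\to0$.

It remains to exclude a zero $b\in\cN_\varepsilon$ of $\sigma$ with a tree over a contact point. Since $G$ acts by log automorphisms, $v(b)$ would be a log map to $X$ near that point. Lemma~\ref{cut} would give a punctured map with one marked point, constrained by the leading coefficient of the principal component. This contradicts (R1) and (R2) for $J_\varepsilon$.
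\end{proof}

Shrink $\cN$ once more, so that the zero set $\cZ$ of $\sigma$ is proper over a disc in the $\varepsilon$-line. Pulling back the Thom class of $\cV$ by $\sigma$ gives
\[
e\in H^{2d}(\cN,\cN\setminus\cZ;\QQ).
\]
The cycle $[\cN_\varepsilon]$ is the cap product of $[\cN]$ with the pullback of the class of a point of the disc. Therefore
\begin{equation}\label{conservation}
\langle e,[\cN_\varepsilon]\rangle=\langle e,[\cN_0]\rangle .
\end{equation}
We compute the two sides.

\subsection{The central fiber}

\begin{lemma}\label{algebraic}
$\langle e,[\cN_0]\rangle=N^A_{pqr}$.
\end{lemma}

\begin{proof}
The Artin fan of $X$ is strict and \'etale over that of $P$. So we may use the stack $\mathfrak M$ of $P$ as a common base for both obstruction theories. By \eqref{convex}, $Q'$ is smooth over $\mathfrak M$, and its virtual class is its fundamental class.

The sequence $0\to\Theta_X\to\Theta_P\to N\to0$ gives a compatible triple of obstruction theories for $\cZ_0\to Q'\to\mathfrak M$. The one for $\cZ_0\to Q'$ is the embedding
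\[
\iota:C_{\cZ_0/Q'}\hookrightarrow\cV|_{\cZ_0}=\pi_*f^*N(-\mathsf x_\out)
\]
induced by pulling back local equations of $X$ under the universal map. Write $[Q']=\sum m_j[Q_j]$ with $Q_j$ integral. Functoriality of virtual pullback \cite[Theorem~4.8]{Ma} gives
\[
N^A_{pqr}=\sum_jm_j\deg0^!_{\cV}[C_{\cZ_0\cap Q_j/Q_j}] .
\]

Let $\mathcal D_j\to\AA^1$ be the deformation of $Q_j$ to this normal cone, with parameter $\lambda$, restricted over $\cN$. If $h_1,\dots,h_l$ are local holomorphic equations for $X$ in $P$, then $(h_i\circ f)/\lambda$ is regular on the universal curve over $\mathcal D_j$. Its value at $\lambda=0$ is the corresponding component of $\iota$. In a suitable smooth frame of $V$ we have $\mathsf s=h+O(|h|^2)$. So $\sigma/\lambda$, defined for $0<\lambda\le1$, extends continuously to $\lambda=0$ by $\iota$.

The zero set of this extended section is the compact set $(\cZ_0\cap Q_j)\times[0,1]$. The fibers of $\mathcal D_j$ over $0$ and $1$ are homologous as Borel--Moore cycles in the preimage of $[0,1]$. Pairing both with the pulled-back Thom class gives
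\[
\langle e,[Q_j\cap\cN]\rangle=\deg0^!_\cV[C_{\cZ_0\cap Q_j/Q_j}].
\]
Now sum over $j$ and use \eqref{central}.
\end{proof}

\subsection{The general fiber}
We first fix orientations. Cauchy--Riemann operators on the plane with given asymptotics and given relative Chern number form a connected and simply connected space, because $\pi_2$ of a unitary group vanishes. The Floer signs come from orienting the determinant line on this space for Chern number zero. Adding the complex operator on $\CC^l$ orients it for the thickened asymptotics.

For Chern number $d$, deform the operator to be complex-linear over a disc, and pass to a subsheaf of colength $d$ there. Give the torsion quotient its complex orientation. These choices form a connected set, so they define an orientation of $\det D_v$. It varies continuously over thickened sections with smooth domain.

\begin{lemma}\label{symplectic}
For small $\varepsilon\ne0$ and $J'$ close to $J_\varepsilon$, the signed number of $J'$-sections near $\cZ_\varepsilon(u,A)$ is $\sgn(u)\langle e,[\cN_\varepsilon]\rangle$.
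\end{lemma}

\begin{proof}
Join $J_\varepsilon$ to $J'$ by a short path $J^\lambda$, $\lambda\in[0,1]$. Let $\cT$ be the space of pairs $(\lambda,v)$, where $v$ is a thickened $J^\lambda$-section with contact orders $(p,q)$ in a small fixed neighborhood of $\cZ_\varepsilon(u,A)$. It is locally compact and metrizable. None of these curves has spheres near the contact points. For $J'$ close to $J_\varepsilon$, the zero set of $\sigma$ on $\cT$ is compact, by Lemma~\ref{nobubble}.

By Lemma~\ref{kernels}, both operators are surjective on $\cN$, and hence on $\cT$. Thus $\cV$ is a bundle on $\cT$, and $\sigma$ defines a class $e\in H^{2d}_c(\cT;\QQ)$. Also, the stratum of curves with $j$ nodes is an orbifold of dimension $2d+1-2j$.

The stratum $\cT^\circ$ of smooth domains is an oriented manifold with boundary at $\lambda=0,1$. Its complement is closed and has dimension at most $2d-1$. So $e$ lifts to $H_c^{2d}(\cT^\circ;\QQ)$. A lift evaluates to zero on the boundary of $\cT^\circ$. Hence the Euler numbers of $\sigma$ at $\lambda=0$ and $\lambda=1$ agree.

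\emph{At $\lambda=1$}, the zeros of $\sigma$ are the $J'$-sections being counted. They have smooth domains and are regular in $X$. The derivative of $\sigma$ at such a zero $v$ is the projection $\ker D_v\to\ker D^V_v$, which is an isomorphism by the snake lemma. To orient $\det D_v$ we may use the preimage of a subsheaf of $v^*N$ of colength $d$. This shows that its orientation is the product of the Floer orientation and that of $\cV_v$. So the local degree of $\sigma$ at $v$ is $\sgn(v)$.

\emph{At $\lambda=0$}, Lemma~\ref{model} identifies the space with an open subset of $\cN_\varepsilon$. It remains to compare its orientation with the complex one. Let $v=v(b)$ have smooth domain. The infinitesimal action
\[
\mathfrak g_0\otimes\cO_\DD\longrightarrow v^*\Theta_{P/\AA^1}
\]
is an isomorphism near $\partial\DD$. It defines a subsheaf with a torsion quotient $F$ of length $d$. On this subsheaf the operator is a small deformation of $D_u\oplus\bar\partial$, so it is invertible with sign $\sgn(u)$. Thus $\ker D_v\cong H^0(F)$, and our orientation is $\sgn(u)$ times the complex one.

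Since $\mathfrak g_0\otimes\cO_{\PP^1}(-\infty)$ has no cohomology, the same sequence for $b$ gives a complex-linear isomorphism $T_b\cN_\varepsilon\cong H^0(F)$. In particular $\cN_\varepsilon$ is smooth at $b$. Under these identifications the derivative of $b\mapsto v(b)$ is the identity, because a variation of $\xi^+$ is a section of $\mathfrak g_0\otimes\cO_\DD$. So the Euler number at $\lambda=0$ is $\sgn(u)\langle e,[\cN_\varepsilon]\rangle$.
\end{proof}

Lemmas~\ref{algebraic} and~\ref{symplectic}, together with \eqref{conservation}, prove Proposition~\ref{local}. This completes the proof of Theorem~\ref{main}.\qed

\end{document}
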